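\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand\RR{{\mathbb R}}
\newcommand\NN{{\mathbb N}}
\newcommand\HH{{\mathbb H}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\pP{{\bf P}}
\newcommand\iI{{\bf I}}
\newcommand\one{{\bf 1}}
\newcommand\p{\partial}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\newcommand\tr{\partial_t+v\cdot\nabla_x}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

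\title[A sharp criterion for full regularity of the Boltzmann equation]
{Global existence and a sharp criterion for full regularity
of the Boltzmann equation with arbitrary angular cross-section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which angular cross-sections make the solutions of the
inhomogeneous Boltzmann equation near an equilibrium smooth. The
cross-section is $|v-v_*|^\gamma b(\cos\theta)$ with $-3<\gamma\le1$, and $b$
is only required to have finite, non-zero momentum transfer. Small data have
unique non-negative global solutions in the whole space. Set
$\psi(r)=\int b\min(1,r^2\theta^2)d\sigma$ and $p=1+\max(-\gamma,0)/2$. All
these solutions are $C^\infty$ for positive time if and only if
$\kappa=\liminf_{r\to\infty}\psi(r)/(\log r)^p$ is infinite. If $\kappa$ is
finite, some of them are smooth on no open set, and the guaranteed Sobolev
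index $s_*(t)$ satisfies $1+s_*(t)\sim(1+\kappa t)^{1/p}$. The negative
results come from analytic continuation in the collision frequency and in the
amplitude of the data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

This paper deals with the Cauchy problem
\begin{equation}\label{BE}
f_t+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
for the density $f(t,x,v)$ of a gas, with $x,v\in\RR^3$. The Boltzmann
collision operator is
\[
Q(g,f)=\int_{\RR^3}\int_{\mathbb S^2}B(v-v_*,\sigma)\{g'_*f'-g_*f\}\,d\sigma dv_*,
\]
where primes and stars indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
We take
\[
B=|v-v_*|^\gamma b(\cos\theta),\qquad -3<\gamma\le1,\qquad
\cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma,\quad 0<\theta\le\frac\pi2,
\]
and write $d\nu(\theta)=2\pi b(\cos\theta)\sin\theta\,d\theta$. Our only
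assumption on $b\ge0$ is that the momentum transfer is finite and non-zero:
\begin{equation}\label{MT}
0<M_b=\int_{]0,\pi/2]}\theta^2d\nu(\theta)<\infty .
\end{equation}
In fact $\nu$ may be any non-negative Borel measure satisfying \eqref{MT}.

Two classes of cross-sections have been studied in depth. Under Grad's cutoff
assumption $\nu$ is finite. Global solutions near equilibrium then go back to
Ukai \cite{ukai}, see also \cite{guo-soft,guo-whole}, and singularities of
the data propagate \cite{BD,DLY}. For inverse power laws,
$b\approx K\theta^{-2-2s}$ with $0<s<1$. In the case $\gamma=0$, $s<1/2$,
Alexandre, Morimoto, Ukai, Xu and Yang \cite[Theorem 1.1]{AMUXY} proved that
small perturbations in $H^k_\ell(\RR^6)$, $k,\ell\ge3$, give unique
non-negative global solutions which are $C^\infty$ for $t>0$. This is the
theorem that we improve. General inverse power laws were treated by Gressman
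and Strain \cite{GS} and in \cite{AMUXY1,AMUXY2,AMUXY3}. Later work lowered
the regularity of the data \cite{MS,DLSS,SS,CNY,DS}, obtained Gevrey and
analytic smoothing \cite{DLL,CLX}, and proved regularity conditional on
macroscopic bounds \cite{IS}. These results use a power law for $b$ from
above and from below. He and Zhou \cite{HZ1,HZ2} proved uniform results for
truncated power laws and truncated Rutherford cross-sections.

Much weaker singularities can regularize. For Debye--Yukawa potentials, where
$b\approx K\theta^{-2}|\log\theta|^m$, smoothing for the spatially
homogeneous equation with $\gamma=0$ was proved by Morimoto, Ukai, Xu and
Yang \cite{MUXY} and refined in \cite{BHRV,GL,TW}. For L\'evy processes, the
classical condition of Hartman and Wintner \cite{HW}, see also \cite{KS},
asks that the symbol grow faster than the logarithm. As far as we know, no
necessary and sufficient condition for smoothing has been given for
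\eqref{BE}. We give one near equilibrium. It is the Hartman--Wintner
condition when $\gamma\ge0$, and it is strictly stronger when $\gamma<0$.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $f=\mu+\sqrt\mu\,g$. With
\[
\Gamma(g,h)=\mu^{-1/2}Q(\sqrt\mu\,g,\sqrt\mu\,h),\qquad
\cL g=\cL_1g+\cL_2g=-\Gamma(\sqrt\mu,g)-\Gamma(g,\sqrt\mu),
\]
problem \eqref{BE} becomes
\begin{equation}\label{CP}
g_t+v\cdot\nabla_xg+\cL g=\Gamma(g,g),\qquad g|_{t=0}=g_0 .
\end{equation}
Put $W=\la v\ra=(1+|v|^2)^{1/2}$ and $H^k_\ell=\{g:W^\ell g\in H^k\}$. The
data belong to a space $X$ with norm
$\|g\|_X^2=\sum_{Z\in\cZ}\|Zg\|^2_{L^2(\RR^6)}$, where $\cZ$ is any one of
the following families.
\begin{itemize}
\item[(A)] For $\gamma>-3/2$, real $k>3/2$ and an integer $\ell\ge0$:
$Z=v^\lambda\la D_x\ra^k$ with $|\lambda|\le\ell$. Thus
$X=H^k(\RR^3_x;L^2_\ell(\RR^3_v))$.
\item[(B)] For $\gamma\ge0$ and integers $k\ge2$, $\ell\ge0$:
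$Z=v^\lambda\p_v^\beta\p_x^\alpha$ with $|\alpha|+|\beta|\le k$,
$|\lambda|\le\ell$. Thus $X=H^k_\ell(\RR^6)$.
\item[(C)] For any $\gamma\in\,]-3,1]$ and an integer $k\ge12$:
$Z=v^\lambda\p_v^\beta\p_x^\alpha$ with $|\alpha|+2|\beta|+|\lambda|/3\le k$.
\end{itemize}
The dissipation space $Y$ is obtained by replacing the $L^2_v$ norm by the
non-isotropic norm \eqref{triple} below. Finally, set
\begin{equation}\label{kappa}
\psi(r)=\int\min(1,r^2\theta^2)\,d\nu(\theta),\qquad
p=1+\frac{\max(-\gamma,0)}2,\qquad
\kappa=\liminf_{r\to\infty}\frac{\psi(r)}{(\log r)^p}\in[0,\infty].
\end{equation}
Here is the main result.

\begin{theo}\label{theo1}
Assume \eqref{MT}. There are $\varepsilon_0,C>0$, depending only on $\gamma$,
$M_b$ and $X$, such that if $\|g_0\|_X\le\varepsilon_0$ and
$\mu+\sqrt\mu\,g_0\ge0$, then \eqref{CP} has a unique solution in
$L^\infty_{loc}([0,\infty[;X)\cap L^2_{loc}([0,\infty[;Y)$. It is continuous
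with values in $X$, and satisfies $\sup_t\|g(t)\|_X\le C\|g_0\|_X$ and
$f=\mu+\sqrt\mu\,g\ge0$. Moreover:
\begin{itemize}
\item[(i)] If $\kappa=\infty$, every such solution belongs to
$C^\infty(]0,\infty[\times\RR^6)$.
\item[(ii)] If $\kappa<\infty$, there is $h\ge0$ with
$\|h\|_X\le\varepsilon_0$ such that, for almost every $z\in\,]0,1[$, the
solution with $g_0=zh$ is $C^\infty$ on no non-empty open subset of
$]0,\infty[\times\RR^6$.
\end{itemize}
\end{theo}

When full regularity fails, we can still say how much regularity is gained.
Let $s_*(t)$ be the supremum of the numbers $s$ such that
$f-\mu\in L^\infty_{loc}([t,\infty[;H^s(\RR^6))$ for every solution given by
Theorem \ref{theo1}.

\begin{theo}\label{theo2}
If $\kappa<\infty$, then for all $t>0$,
\[
c\,(1+\kappa t)^{1/p}\le1+s_*(t)\le C\,(1+\kappa t)^{1/p},
\]
where $c,C>0$ depend only on $\gamma$, $M_b$ and $X$.
\end{theo}

\begin{rema}
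(1) For inverse power laws $\psi(r)\sim r^{2s}$, so case (B) contains
\cite[Theorem 1.1]{AMUXY} for integer $k,\ell$. The uniqueness class
$L^\infty_tH^3_3$ used there lies in our class for (A) with $k=2$, $\ell=0$.

(2) If $b\approx K\theta^{-2}|\log\theta|^m$ with $m\ge0$, then
$\psi(r)\sim(\log r)^{1+m}$. Full regularity holds exactly when $m>p-1$. For
$m=p-1$ the index $s_*(t)$ grows like $t^{1/p}$, and for $m<p-1$ it stays
bounded.

(3) No pointwise bound on $b$ is involved. For example,
$\nu=\sum_{j\ge1}2^{-j}\theta_j^{-2}\delta_{\theta_j}$ with
$0<\theta_j\le2^{-j}$ has $\psi(r)\ge r/2$ for large $r$. Hence
$\kappa=\infty$, however sparse the angles are.

(4) Assumption \eqref{MT} cannot be relaxed. If $M_b=\infty$, then by
\eqref{gap} the Dirichlet form of $\cL$ is infinite outside its null space.

(5) We only treat cross-sections of product form. For inverse power laws,
rougher data than ours are allowed in several of the works quoted above, and
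we have not optimized $k$ in (C).
\end{rema}

The exponent $p$ has a simple heuristic explanation. At speed $\rho$, an
oscillation of frequency $R$ has size about $e^{-c\rho^2}$ and is damped at a
rate about $\rho^\gamma\psi(R)$. When $\gamma<0$, the least value of
$\rho^2+t\rho^\gamma\psi(R)$ is of order $(t\psi(R))^{1/p}$, and this must be
compared with $\log R$.

The main difficulty is to bound from below an oscillation which has been
damped by a large power of $R$, since it is then far smaller than the errors
in a perturbative argument. We multiply $\cL$ by a complex parameter. For
small values of the parameter the evolution is close to free transport, and a
harmonic measure estimate carries this information to any given time
interval. A filter in time shows that the fast particles transmit their
singularities to every open set of velocities. A second analytic
continuation, in the amplitude, leads from the linearized equation to the
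nonlinear one.

In Section \ref{s2} we define the non-isotropic norm and estimate the
collision operator one angle at a time. Section \ref{s3} treats derivatives
and weights, and Section \ref{s4} the linear equation. Uniqueness and
non-negativity are proved in Section \ref{s5}, the gain of regularity in
Section \ref{s6}, and global existence in Section \ref{s7}. The last section
contains the negative results.

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$.
Unless stated otherwise, constants depend only on $\gamma,M_b,X$. We fix a
smooth $\chi:[0,\infty[\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty[$, and put $\chi_\rho(v)=\chi(|v|/\rho)$. The symbol $[m]$ denotes
a Schwartz norm of $m\in\cS(\RR^3_v)$ of fixed, sufficiently high order. The
$L^2_v$-orthogonal projection onto
$\cN=\mathrm{span}\{\sqrt\mu,v_j\sqrt\mu,|v|^2\sqrt\mu\}$ is $\pP$.

\numberwithin{equation}{subsection}

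\section{Non-isotropic norms}\label{s2}

In this section all functions depend on velocity only.

\subsection{Definition and properties}

Set $Dg=(Wg,\nabla g,v\wedge\nabla g)$, and let $V_0,V_1$ be the spaces with
norms
\[
|g|_0=\|W^{\gamma/2}g\|_{L^2},\qquad |g|_1=|Dg|_0 .
\]
These are the dissipation norms of the cutoff equation and of the Landau
equation \cite{guo-landau}. Using Peetre's $K$-functional \cite{BL}, define
\begin{equation}\label{triple}
K(\theta,g)^2=\inf_{g=g_0+g_1}\big(|g_0|_0^2+\theta^2|g_1|_1^2\big),\qquad
\tn g^2=\int K(\theta,g)^2d\nu(\theta).
\end{equation}
This norm takes the place of the one introduced in \cite{AMUXY}. It is
suggested by the description in \cite{LMPX} of $\cL$, for Maxwellian
molecules, as essentially a fractional power of the Landau operator.

If $A$ is the self-adjoint operator in $V_0$ with form $|\cdot|_1^2$, then
$K(\theta,\cdot)^2$ is the form of $\theta^2A(1+\theta^2A)^{-1}$. Hence
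$V=\{\tn g<\infty\}$ is a Hilbert space in which $V_1$, and therefore
$C_0^\infty$, is dense. Its dual for the $L^2$ pairing is $V'$. A linear
operator with norm at most $M$ on $V_0$ and on $V_1$ has norm at most $M$ on
$V$. This applies to translations, to $\chi_\rho$, and to multiplication by
$e^{iw\cdot v}$ or $e^{-\epsilon|v|^2}$.

Put $\|f\|_\sharp=\|f\|_{L^2}$ if $\gamma>-3/2$, and
$\|f\|_\sharp=\|f\|_{L^2}+\|f\|_{L^\infty}$ otherwise. Define
$\tn\cdot_\sharp$ by using $\|\cdot\|_\sharp$ instead of $\|\cdot\|_{L^2}$ in
$|\cdot|_0$ and $|\cdot|_1$. For real $G$, let $G_\pm=\max(\pm G,0)$.

\begin{lemm}\label{norm}
\begin{itemize}
\item[(a)] $|g|_0\lesssim\tn g\lesssim|g|_1$. If $|g|_0\le M$ and
$|g|_1\le Mr$, then $\tn g^2\le M^2\psi(r)$.
\item[(b)] For $\rho,R\ge1$,
$\ \psi(R)\|\one_{|D_v|\ge R}(\chi_\rho g)\|_{L^2}^2\lesssim\rho^{2p-2}\tn g^2$.
\item[(c)] $\tn g_\sharp\lesssim\sum_{|\beta|\le2}\tn{\p^\beta g}$.
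\item[(d)] $\tn{(\sqrt\mu+g)_-}\lesssim\tn g$, and the same holds for
$\tn\cdot_\sharp$.
\end{itemize}
\end{lemm}

\begin{proof}
Part (a) follows from
$\theta|g|_0\lesssim K(\theta,g)\le\min(|g|_0,\theta|g|_1)$. If $g=g_0+g_1$,
then
\[
\|\one_{|D_v|\ge R}(\chi_\rho g)\|_{L^2}\lesssim
\rho^{p-1}(|g_0|_0+R^{-1}|g_1|_1).
\]
Multiplying by $\min(1,R\theta)$, minimizing, squaring and integrating gives
(b). For (c), write $g$ as the convolution of $(1-\Delta)g$ with
$e^{-|v|}/(4\pi|v|)$. This convolution commutes with $\nabla$ and
$v\wedge\nabla$, and maps $L^2$ into $L^2\cap L^\infty$ with any polynomial
weight. For (d), note that $(\sqrt\mu+g)_-$ differs from $(\sqrt\mu+g_1)_-$
by at most $|g_0|$. Where the latter does not vanish,
$|D\sqrt\mu|\lesssim W\sqrt\mu\le W|g_1|$. Hence
$|D(\sqrt\mu+g_1)_-|\lesssim|Dg_1|$.
\end{proof}

\subsection{Upper bound estimates}

Write $v=v_*+r\omega$ with $|\omega|=1$. Let $e$ run over the unit circle
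orthogonal to $\omega$, with normalized measure $de$, and put
$d\Pi=dv\,dv_*\,de$. Set $\omega_\tau=\omega\cos\tau+e\sin\tau$ and
$e_\tau=\p_\tau\omega_\tau$. A collision with $\sigma=\omega_\tau$ produces
the velocities
\[
v^\tau=v_*+r\cos(\tau/2)\,\omega_{\tau/2},\qquad v_*^\tau=v+v_*-v^\tau,
\]
and
\begin{equation}\label{dv}
\p_\tau v^\tau=\frac r2\big(\cos(\tau/2)\,e_{\tau/2}-\sin(\tau/2)\,\omega_{\tau/2}\big).
\end{equation}
Primes refer to $\tau=\theta$. We use the two usual changes of variables, cf.
\cite{ADVW}. The first is the pre-postcollisional involution
$(v,v_*,e)\mapsto(v^\tau,v^\tau_*,-e_\tau)$, which preserves $r$ and $d\Pi$.
The second holds for fixed $v_*$:
\begin{equation}\label{regular}
\iint H(r,v^\tau,e_{\tau/2})\,dv\,de=c_\tau^{-3}\iint H(r/c_\tau,v,e)\,dv\,de,
\qquad c_\tau=\cos(\tau/2).
\end{equation}
Both follow from the invariance of the measure on orthonormal pairs
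$(\omega,e)$ under rotations and reflections in their plane.

For $m\in\cS$, define $\cT(f,g;m)=\iint Bm_*(f'_*g'-f_*g)\,d\sigma dv_*$ by
\begin{equation}\label{defT}
\int\cT(f,g;m)h\,dv=\int T_\theta\,d\nu(\theta),\qquad
T_\theta=\int r^\gamma f_*\,g\,(m'_*h'-m_*h)\,d\Pi .
\end{equation}
Then $\Gamma(f,g)=\cT(f,g;\sqrt\mu)$.

\begin{prop}\label{upper}
For $m,\phi\in\cS$,
\begin{align}
\|\cT(f,g;m)\|_{V'}&\lesssim[m]\min\big\{\|f\|_\sharp\tn g,\ \|f\|_{L^2}\tn g_\sharp\big\},\label{up1}\\
\|\cT(f,\phi;m)\|_{V'}&\lesssim[m][\phi]\,\|W^{-2}f\|_{L^2}.\label{up2}
\end{align}
\end{prop}

\begin{proof}
Let $[m]=1$. If $\gamma>-3/2$, put $\varpi_0=1$ and
$\varpi_1=1+r^{2\gamma}\one_{r\le1}$. Otherwise put
$\varpi_0=\varpi_1=1+r^\gamma\one_{r\le1}$. In both cases
\begin{equation}\label{varpi}
r^\gamma\lesssim\la r\ra^\gamma(\varpi_0\varpi_1)^{1/2},\qquad
\sup_v\int\varpi_1\la v_*\ra^{-4}dv_*\lesssim1 .
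\end{equation}
Define
\[
N(f,G)^2=\iint\varpi_0\min\Big(1,\frac{\la v\ra^4}{\la v_*\ra^4}\Big)
\la v\ra^\gamma|f_*|^2|G|^2dv\,dv_* .
\]
Then $N(f,G)$ is bounded, up to a constant, by each of
\begin{equation}\label{three}
\|f\|_\sharp|G|_0,\qquad\|f\|_{L^2}\|W^{\gamma/2}G\|_\sharp,\qquad
\|W^{-2}f\|_{L^2}\|W^{2+\gamma/2}G\|_\sharp .
\end{equation}
We claim that, uniformly in $\theta$,
\begin{equation}\label{four}
|T_\theta|\lesssim\theta^{i+j}N(f,D^ig)\,|h|_j,\qquad i,j\in\{0,1\}.
\end{equation}
Given this, any decompositions $g=g_0+g_1$ and $h=h_0+h_1$ yield
\[
|T_\theta|\lesssim\big(N(f,g_0)+\theta N(f,Dg_1)\big)\big(|h_0|_0+\theta|h_1|_1\big).
\]
We insert \eqref{three}, minimize, and use the Cauchy--Schwarz inequality in
$\nu$. This proves the proposition, so it remains to check \eqref{four}.

\smallskip\noindent{\bf Step 1. Large jumps.}
We have $|v'-v'_*|=r$ and
$|v_*-v'_*|\le|v-v'_*|=r\cos(\theta/2)\sim r$. So $\la r\ra$, $\la v\ra$ and
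$\la v'\ra$ are comparable up to powers of $\la v'_*\ra$, and
$\la v_*\ra\lesssim\la v\ra\la v'_*\ra$. These powers are absorbed by $m'_*$.
By \eqref{varpi}, the Cauchy--Schwarz inequality and the involution,
\[
\int r^{\gamma+i+j}|f_*g\,m'_*h'|\,d\Pi\lesssim N(f,W^ig)
\Big(\int\varpi_1\la v'_*\ra^{-4}\la v'\ra^{\gamma+2j}|h'|^2d\Pi\Big)^{1/2}
\lesssim N(f,W^ig)|W^jh|_0 .
\]
The term with $m_*h$ is the case $\theta=0$ of this bound. This proves
\eqref{four} for $i=j=0$. Since $1-\chi(\theta r)\le(\theta r)^{i+j}$, in the
other cases we may replace $r^\gamma$ by $r^\gamma\chi(\theta r)$.

\smallskip\noindent{\bf Step 2. Small jumps.}
Now $\theta r\le2$, so $|v^\tau-v|=|v_*^\tau-v_*|\le1$ for
$0\le\tau\le\theta$. The Cauchy--Schwarz inequality, \eqref{regular} and
\eqref{varpi} give, for $\tau_1,\tau_2\in[0,\theta]$,
\begin{equation}\label{near}
\int_{\theta r\le2}r^\gamma\la v_*\ra^{-7}|f_*||G(v^{\tau_1})||H(v^{\tau_2})|\,d\Pi
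\lesssim N(f,G)|H|_0 .
\end{equation}
From \eqref{dv}, we get
\begin{equation}\label{diff}
|\p_\tau g(v^\tau)|\le|(v^\tau-v_*)\wedge\nabla g(v^\tau)|+r\tau|\nabla g(v^\tau)|
\lesssim\la v_*\ra|Dg|(v^\tau).
\end{equation}
Since $v'_*-v_*=\frac r2((1-\cos\theta)\omega-e\sin\theta)$, Taylor's formula
gives
\begin{equation}\label{diffm}
|m'_*-m_*|\lesssim\theta r\la v_*\ra^{-10},\qquad
\Big|\int(m'_*-m_*)\,de\Big|\lesssim\theta^2\la r\ra^2\la v_*\ra^{-10}.
\end{equation}
Also $\la r\ra\lesssim\la v^\tau\ra\la v_*\ra$, so each factor $\la r\ra$ can
be placed on $g$ or on $h$ at the cost of one $D$.

For $(i,j)=(0,1)$, apply \eqref{near}--\eqref{diffm} to
\[
g(m'_*h'-m_*h)=m'_*g(h'-h)+(m'_*-m_*)gh .
\]
For $(i,j)=(1,0)$, write the same expression as
\[
m'_*(g-g')h'+(m'_*-m_*)g'h'+m_*(g'h'-gh).
\]
The first two terms are treated as before. By \eqref{regular}, the third
contributes
\[
\iint\big(c_\theta^{-3-\gamma}\chi(\theta r/c_\theta)-\chi(\theta r)\big)
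r^\gamma f_*m_*gh\,dv\,dv_*,
\]
where the bracket is $O(\theta^2)$ and vanishes for $\theta r>2$. This is the
cancellation lemma of \cite{ADVW}. For $(i,j)=(1,1)$, we use
\begin{align*}
g(m'_*h'-m_*h)={}&(m'_*-m_*)g(h'-h)+(m'_*-m_*)gh\\
&+m_*\int_0^\theta\big(g-g(v^\tau)\big)\p_\tau h(v^\tau)\,d\tau
+m_*\int_0^\theta g(v^\tau)\,\p_\tau v^\tau\cdot\nabla h(v^\tau)\,d\tau .
\end{align*}
The first three terms give $\theta^2N(f,Dg)|h|_1$, the second after
integration in $e$. In the last one insert \eqref{dv}. By \eqref{regular},
the component along $e_{\tau/2}$ becomes odd in $e$ and has integral zero.
The other component is bounded by $r\tau|m_*|(|g||\nabla h|)(v^\tau)$, and
\eqref{near} applies again.
\end{proof}

Since $\gamma/2>-2$, we have $\|W^{-2}f\|_{L^2}\le\min(\|f\|_{L^2},|f|_0)$.
In particular $\cL:V\to V'$ is bounded.

\subsection{Coercivity}

For real $G=G(v,v_*)$, put $\cE_\theta(G)=\int r^\gamma(G'-G)^2d\Pi$. The
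usual symmetrization shows that $\cL$ is symmetric, and that
\[
(\cL_1g,g)=\frac12\int\cE_\theta(\sqrt{\mu_*}\,g)\,d\nu,\qquad
(\cL g,g)=\frac14\int\cE_\theta(\sqrt{\mu_*}\,g+g_*\sqrt\mu)\,d\nu .
\]
We shall use the following classical fact, see \cite{guo-soft} and
\cite[Theorem 1.1]{mouhot}: if $b$ is constant and $-3<\gamma\le1$, then
$(\cL g,g)\gtrsim|(\iI-\pP)g|_0^2$.

\begin{prop}\label{coer}
Under \eqref{MT}, $(\cL g,g)\sim\tn{(\iI-\pP)g}^2$.
\end{prop}

\begin{proof}
Only the lower bound remains, and we may take $g\in\cS$ real. The Legendre
polynomials satisfy
\begin{equation}\label{leg}
1-P_l(\cos\theta)\gtrsim\min(1,l^2\theta^2),\qquad0<\theta\le\pi/2 .
\end{equation}
Indeed, $P_l(\cos\theta)=\sum_{j=0}^la_ja_{l-j}\cos((l-2j)\theta)$ with
$a_j=4^{-j}\binom{2j}j$. The coefficients have sum $1$ and are
$\gtrsim(l+1)^{-1}$. So the left side of \eqref{leg} dominates the mean over
$j$ of $1-\cos((l-2j)\theta)$, which equals
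$1-\frac{\sin(l+1)\theta}{(l+1)\sin\theta}$. This mean is
$\gtrsim l^2\theta^2$ if $l\theta\le\pi$, and at least $1/2$ otherwise.

\smallskip\noindent{\bf Step 1.}
For fixed $v+v_*$ and $r$, expand $G$ in spherical harmonics of $\omega$. The
form $\cE_\theta$ is diagonal, with coefficients
$2r^\gamma(1-P_l(\cos\theta))$. By \eqref{leg},
$\cE_\theta\gtrsim\theta^2\cE_\tau$ for every angle $\tau$. Averaging in
$\tau$ and using the result for constant $b$, we obtain
\begin{equation}\label{gap}
\cE_\theta(\sqrt{\mu_*}\,g+g_*\sqrt\mu)\gtrsim\theta^2|(\iI-\pP)g|_0^2 .
\end{equation}

\smallskip\noindent{\bf Step 2.}
We next prove that
\begin{equation}\label{L1}
K(\theta,g)^2\lesssim\cE_\theta(\sqrt{\mu_*}\,g)+\theta^2|g|_0^2 .
\end{equation}
Suppose first that $\gamma=0$. Consider the orthogonal basis of Hermite
functions $g$ for which $\widehat{\sqrt\mu g}(\eta)=|\eta|^nY_l(\eta/|\eta|)\hat\mu(\eta)$,
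where $Y_l$ is a spherical harmonic of degree $l$ and $n-l\in2\NN$. By
Bobylev's formula \cite{bobylev}, the gain part of $Q(\mu,F)$ at angle
$\theta$ has Fourier transform $\int\hat\mu(\eta^-)\hat F(\eta^+)de$, with
$\eta^\pm=(\eta\pm|\eta|\sigma)/2$. Hence
$\frac12\cE_\theta(\sqrt{\mu_*}g)$ is diagonal in this basis, with the
well-known eigenvalues $1-c_\theta^nP_l(c_\theta)$. If $P_l(c_\theta)<0$, the
eigenvalue exceeds $1$. Otherwise it is at least
$\max(1-c_\theta^n,1-P_l(c_\theta))$. In both cases it is
$\gtrsim\min(1,\theta^2(n+l^2))$. On the other hand, $|g|_1^2$ is equivalent
to the diagonal form with coefficients $1+n+l^2$. Taking for $g_1$ the part
of $g$ on which $\theta^2(n+l^2)\le1$, we get \eqref{L1}.

For general $\gamma$, let $0<\epsilon,\delta\le1$ and set
\[
G=\sqrt{\mu_*}\,g,\qquad w=\la v\ra^{\gamma/2}e^{-\epsilon|v_*|^2},\qquad H=wG .
\]
Up to a dilation by $\sqrt{1+4\epsilon}$, the case $\gamma=0$ applies to $H$.
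Thus, uniformly in $\epsilon$,
\[
K(\theta,g)^2\lesssim\int(H'-H)^2d\Pi+\theta^2|g|_0^2 .
\]
The part $r\le\delta$ of this integral is a non-negative quadratic form in
$g$. It is $\lesssim\delta^3|g|_0^2$. Since
$|H'-H|\le r\int_0^\theta|\nabla H|(v^\tau,v_*^\tau)d\tau$, it is also
$\lesssim\delta^3\theta^2|g|_1^2$. It is therefore
$\lesssim\delta^3K(\theta,g)^2$.

In the part $r>\delta$, the involution allows us to assume, at the cost of a
factor $2$, that
\[
d:=|v_*|^2-|v'_*|^2=|v'|^2-|v|^2\ge0 .
\]
Write $H'-H=w'(G'-G)+(w'-w)G$. As $w'^2\le C_{\epsilon,\delta}r^\gamma$, the
first term contributes at most $C_{\epsilon,\delta}\cE_\theta(G)$. For the
second, note that
\[
d\le\min(|v_*|^2,|v_*|r\theta)\lesssim\la v_*\ra^2\min(1,\theta\la v\ra),\qquad
w'=(\la v\ra^2+d)^{\gamma/4}e^{-\epsilon(|v_*|^2-d)} .
\]
The mean value theorem in $d$ gives
\[
|w'-w|\lesssim\la v_*\ra^3\la v\ra^{\gamma/2}(\epsilon+\la v\ra^{-2})\min(1,\theta\la v\ra).
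\]
Since $|\min(1,\theta W)g|_0\lesssim K(\theta,g)$, this term contributes
$\lesssim\epsilon^2K(\theta,g)^2+\theta^2|g|_0^2$. Taking $\epsilon$ and
$\delta$ small proves \eqref{L1}.

\smallskip\noindent{\bf Step 3.}
Let $\pP g=0$. Integrating \eqref{L1} and applying \eqref{up2} to $\cL_2$, we
find
\[
\tn g^2\lesssim(\cL g,g)+|g|_0\tn g+|g|_0^2 .
\]
By \eqref{gap}, $|g|_0^2\lesssim(\cL g,g)$, and the proposition follows.
\end{proof}

\section{Commutator estimates}\label{s3}

\subsection{Leibniz formulas}

If $\tau$ is a translation in $v$ and $q$ is a linear combination of
$v_1,v_2,v_3,|v|^2$, then \eqref{defT} gives
\begin{equation}\label{sym}
\tau\cT(f,g;m)=\cT(\tau f,\tau g;\tau m),\qquad
e^q\cT(f,g;m)=\cT(e^qf,e^qg;e^{-q}m).
\end{equation}
We use the second identity with $q=iw\cdot v$, and with $q=-\epsilon|v|^2$
when $m=\sqrt\mu$. Differentiating these identities, we see that weights obey
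the same rule as derivatives:
\begin{equation}\label{leib}
\begin{aligned}
\p_{v_j}\cT(f,g;m)&=\cT(\p_{v_j}f,g;m)+\cT(f,\p_{v_j}g;m)+\cT(f,g;\p_{v_j}m),\\
v_j\cT(f,g;m)&=\cT(v_jf,g;m)+\cT(f,v_jg;m)-\cT(f,g;v_jm).
\end{aligned}
\end{equation}
Since $V'\subset H^{-1}_{-2}$, it follows that $\cT$ is continuous from
$\cS\times\cS\times\cS$ to $\cS$. In particular $\cL$ is continuous on $\cS$.

\subsection{Weighted estimates in $\RR^6_{x,v}$}

Set
\[
\|g\|_Y^2=\sum_{Z\in\cZ}\|Zg\|^2_{L^2_xV},\qquad
\|S\|_{Y_-}^2=\sum_{Z\in\cZ}\|ZS\|^2_{L^2_xV'} .
\]
Sobolev's inequality and Lemma \ref{norm}(c) give
\begin{equation}\label{sob}
\sup_x\|g\|_\sharp\lesssim\|g\|_X,\qquad\sup_x\tn g_\sharp\lesssim\|g\|_Y .
\end{equation}
Write $Z'\prec Z$ if $(|\beta'|,|\lambda'|)$ strictly precedes
$(|\beta|,|\lambda|)$ in lexicographic order.

\begin{prop}\label{comm}
For $m,\phi\in\cS(\RR^3_v)$ and $Z\in\cZ$,
\begin{gather}
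\|\cT(f,g;m)\|_{Y_-}\lesssim[m]\|f\|_X\|g\|_Y,\label{bil}\\
\|\cT(\phi,g;m)\|_{Y_-}\lesssim[m][\phi]\|g\|_Y,\qquad
\|\cT(f,\phi;m)\|_{Y_-}\lesssim[m][\phi]\|f\|_X,\label{lin}\\
\big\|[v\cdot\nabla_x+\cL,Z]u\big\|_{L^2_xV'}\lesssim
\sum_{Z'\in\cZ,\,Z'\prec Z}\|Z'u\|_{L^2_xV}.\label{com}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{leib}, $Z\cT(f,g;m)$ is a sum of terms $\cT(Z_1f,Z_2g;Z_3m)$ in
which the factors of $Z$ are distributed among the arguments. Proposition
\ref{upper} gives \eqref{lin} at once. For \eqref{bil} we use \eqref{up1}.
In case (A), only $v^\lambda$ is distributed. We take the Fourier transform
in $x$ and use $\la\xi\ra^k\lesssim\la\xi-\xi'\ra^k+\la\xi'\ra^k$, Young's
inequality and $k>3/2$. In case (B), an undifferentiated factor is estimated
in $L^\infty_x$. If both factors are differentiated, both are estimated in
$L^4_x$, by $H^1\subset L^4$. In case (C), one of $Z_1,Z_2$ has degree
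$|\alpha|+2|\beta|+|\lambda|/3\le k/2\le k-6$. That factor can take two more
derivatives in $x$ and two in $v$, so its $\sharp$ norm is bounded in $x$.

The commutator $[\cL,Z]u$ consists of terms $\cT(\phi,Z'u;m)$ and
$\cT(Z'u,\phi;m)$ with $Z'\prec Z$, to which Proposition \ref{upper} applies.
The commutator with $v\cdot\nabla_x$ vanishes in case (A). Otherwise it
consists of terms in which one $\p_{v_j}$ in $Z$ is replaced by $\p_{x_j}$.
For these we use $\|G\|_{V'}\lesssim|W^{-\gamma}G|_0$. In case (B),
$W^{-\gamma}\le1$. In case (C), the replacement leaves room for three more
powers of $v$.
\end{proof}

\section{The linear equation}\label{s4}

\subsection{Energy identities}

Suppose that $u\in L^\infty([0,T];L^2)\cap L^2([0,T];L^2_xV)$ and
$(\tr)u=S\in L^2([0,T];L^2_xV')$. Then $u\in C([0,T];L^2)$, and for real $u$,
\begin{equation}\label{id}
\frac d{dt}\|u\|_{L^2}^2=2(S,u),\qquad
\frac d{dt}\|(\sqrt\mu+u)_-\|_{L^2}^2=-2\big(S,(\sqrt\mu+u)_-\big).
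\end{equation}
To see this, multiply $u$ by $\chi_\rho$ and mollify in $(t,x)$. These
operations commute with $\tr$, and converge strongly to the identity in
$L^2_{t,x}V$, $L^2_{t,x}V'$ and $L^2_{t,x,v}$. The identities hold for the
approximations, and the first one, applied to their differences, gives
continuity in time. In the second one the negative parts converge weakly in
$L^2_{t,x}V$, by Lemma \ref{norm}(d).

\subsection{Existence and energy estimate}

\begin{theo}\label{linear}
For $u_0\in X$ and $S\in L^2([0,T];Y_-)$, the problem
\begin{equation}\label{LE}
(\tr+\cL)u=S,\qquad u|_{t=0}=u_0,
\end{equation}
has a unique solution in $L^\infty([0,T];L^2)\cap L^2([0,T];L^2_xV)$. It
belongs to $C([0,T];X)\cap L^2([0,T];Y)$. There are constants $c_Z>0$ such
that $E(u)=\sum c_Z\|Zu\|^2_{L^2}$ satisfies
\begin{equation}\label{energy}
\frac d{dt}E(u)+c\|u\|_Y^2\lesssim\|S\|_{Y_-}^2+\|W^{-2}u\|^2_{H^k_xL^2_v}.
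\end{equation}
\end{theo}

\begin{proof}
Proposition \ref{coer} gives
\begin{equation}\label{gard}
(\cL u,u)\ge c\tn u^2-C\|\pP u\|_{L^2_v}^2 .
\end{equation}
Replace $v\cdot\nabla_x$ by the bounded skew-adjoint operator
$\chi_\rho v\cdot\nabla_x\one_{|D_x|\le\rho}$. The variational theory of
parabolic equations \cite{LM}, in the space $L^2_x(V\cap L^2)$, gives a
solution for $u_0\in L^2$ and $S\in L^2_{t,x}V'$. Its bounds do not depend on
$\rho$, so a weak limit solves \eqref{LE}. Uniqueness follows from \eqref{id}
and \eqref{gard}.

Now apply $Z$. Since $\|\pP Zu\|_{L^2}\lesssim\|W^{-2}u\|_{H^k_xL^2_v}$, we
get from \eqref{com} and \eqref{gard} that
\[
\frac d{dt}\|Zu\|_{L^2}^2+c\|Zu\|_{L^2_xV}^2\lesssim\|S\|^2_{Y_-}
+\|W^{-2}u\|^2_{H^k_xL^2_v}+\sum_{Z'\prec Z}\|Z'u\|^2_{L^2_xV}.
\]
This is justified by induction along $\prec$. The operators in $x$ alone
commute with the equation. For any other $Z$, replace its outermost factor
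$\p_{v_j}$ or $v_j$ by a difference quotient or by
$(e^{i\epsilon v_j}-1)/(i\epsilon)$. By \eqref{sym}, the commutators are
bounded uniformly in terms of the preceding $Z'$, and we pass to the limit.
Summing, with coefficients $c_Z$ that decrease fast enough along $\prec$,
gives \eqref{energy}.
\end{proof}

\section{Qualitative properties of the solutions}\label{s5}

In this section and the next, $g$ is a real solution of \eqref{CP} such that
\begin{equation}\label{small}
\|g\|_{L^\infty([0,\infty[;X)}\le\varepsilon_1,\qquad g\in L^2_{loc}([0,\infty[;Y),
\end{equation}
where $\varepsilon_1$ is small in terms of $\gamma,M_b,X$. Such solutions are
constructed in Section \ref{s7}.

\subsection{Uniqueness}

Let $\bar g\in L^\infty([0,T];X)\cap L^2([0,T];Y)$ be another solution with
the same data. It need not be small. The difference $u=\bar g-g$ solves
$(\tr+\cL)u=\Gamma(g,u)+\Gamma(u,\bar g)$. By \eqref{up1}, \eqref{sob} and
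\eqref{gard},
\begin{equation}\label{uniq}
\frac d{dt}\|u\|_{L^2}^2+c\|u\|^2_{L^2_xV}\lesssim\|u\|^2_{L^2}
+\varepsilon_1\|u\|^2_{L^2_xV}+\|\bar g\|_Y\|u\|_{L^2}\|u\|_{L^2_xV}.
\end{equation}
Since $\|\bar g\|_Y^2$ is integrable in time, Gronwall's lemma gives $u=0$.

\subsection{Non-negativity}

Let $G=\sqrt\mu+g$ and $u=G_-$, and assume $u(0)=0$. We have
$(\tr)G=\Gamma(G,G)$ and $G=G_+-u$. By \eqref{id},
\[
\frac12\frac d{dt}\|u\|^2_{L^2}=(\Gamma(G,u),u)+(\Gamma(u,G_+),u)-(\Gamma(G_+,G_+),u).
\]
As $G_+u=0$, formula \eqref{defT} shows that $(\Gamma(G_+,G_+),u)\ge0$. The
first two terms add up to
\[
-(\cL u,u)+(\Gamma(g,u),u)+(\Gamma(u,g+u),u).
\]
By Lemma \ref{norm}(d), $\sup_x\tn{g+u}_\sharp\lesssim\|g\|_Y$. Hence $u$
satisfies \eqref{uniq} with $g$ in place of $\bar g$, and $u=0$. Thus
$f\ge0$.

\section{Full regularity}\label{s6}

This section proves Theorem \ref{theo1}(i) and the lower bound in Theorem
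\ref{theo2}.

\subsection{Formulation by finite differences}

For a small $\epsilon>0$, fixed below, put
\[
\tilde g=e^{-\epsilon|v|^2}g,\qquad M=e^{-\epsilon|v|^2}\sqrt\mu,\qquad
m=e^{\epsilon|v|^2}\sqrt\mu .
\]
Then $f-\mu=m\tilde g$, and by \eqref{sym},
\begin{equation}\label{tilde}
(\tr)\tilde g=\cT(M+\tilde g,\tilde g;m)+\cT(\tilde g,M;m).
\end{equation}
For $a=(y,w)\in\RR^6$, define the Galilean translation and its increment by
\[
(\tau G)(t,x,v)=G(t,x+y+tw,v+w),\qquad\delta_a=\tau-1 .
\]
Both commute with $\tr$. An iteration on increments is also the basis of the
higher regularity in \cite{IS}.

\begin{theo}\label{gain}
There are $\epsilon,C_1>0$ with the following property. Let
$0<\kappa'<\kappa$, $N\in\NN$, $t_N=C_1N^p/\kappa'$ and $T>t_N$. Then, as
$a\to0$,
\begin{equation}\label{HN}
\|\delta_a^N\tilde g\|_{L^\infty([t_N,T];X)}+\|\delta_a^N\tilde g\|_{L^2([t_N,T];Y)}
=O(|a|^{N/2}).
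\end{equation}
\end{theo}

The case $N=0$ is \eqref{small}. Assume \eqref{HN} for all orders less than
$N$, and put $u=\delta_a^N\tilde g$ on $[t_{N-1},T]$, with $N|a|\le1$.
Constants in $O(\cdot)$ and constants written $C_N$ may depend on everything
except $a$ and $t$. All other constants are independent of $N,T,\kappa'$.

By \eqref{sym},
\[
\delta_a^N\cT(F,G;m)=\sum_{i+j+l=N}\frac{N!}{i!\,j!\,l!}\,
\cT(\tau^l\delta_a^iF,\tau^{i+l}\delta_a^jG;\delta_a^lm).
\]
Hence $(\tr+\cL)u=S_1+S_2$, where
\[
S_1=\big\{\cT(M+\tilde g,u;m)-\cT(\sqrt\mu,u;\sqrt\mu)\big\}
+\cT(u,\tau^N(M+\tilde g);m)+\cL_2u,
\]
and $S_2$ collects the terms in which each $\tilde g$ carries fewer than $N$
differences. Each difference falling on $M$ or $m$ gives a factor $O(|a|)$.
So the induction hypothesis and Proposition \ref{comm} yield
\[
\|S_2\|_{L^2([t_{N-1},T];Y_-)}=O(|a|^{N/2}),\qquad
\|S_1\|_{Y_-}\le C(\epsilon+\varepsilon_1)\|u\|_Y+C_N(1+\|g\|_Y)\|u\|_X .
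\]
We now fix $\epsilon$ and $\varepsilon_1$ small, independently of $N$. With
\[
\cR=C_N(1+\|g\|_Y)\|u\|_X+\|S_2\|_{Y_-},
\]
estimates \eqref{energy} and \eqref{com} give
\begin{equation}\label{Eu}
\frac d{dt}E(u)+c\|u\|_Y^2\lesssim\cR^2,\qquad
\|(\tr)Zu\|_{L^2_xV'}\lesssim\|u\|_Y+\cR .
\end{equation}
Let $(\xi,\eta)$ be the variables dual to $(x,v)$, and set
\[
R=|a|^{-1/8},\qquad\rho^2=\frac{12N}\epsilon\log R,\qquad
\Lambda=\kappa'\Big(\frac{12N}\epsilon\Big)^{1-p}\log R .
\]
We shall show that $u$ is damped at the rate $c\Lambda$, up to negligible
errors.

\subsection{Damping in the velocity variable}

For small $a$ we have $\psi(R)\ge\kappa'(\log R)^p$, that is,
$\Lambda\le\rho^{2-2p}\psi(R)$. By Lemma \ref{norm}(b),
\begin{equation}\label{highv}
\Lambda\|\one_{|\eta|\ge R}\,\widehat{\chi_\rho Zu}\|^2_{L^2}\lesssim\|u\|_Y^2 .
\end{equation}
Large velocities are controlled by the Gaussian factor in $\tilde g$:
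\begin{equation}\label{err1}
\|(1-\chi_\rho)Zu\|_{L^2}=O(e^{-\epsilon\rho^2/2})=O(R^{-6N}).
\end{equation}
Also, $\delta_a^N:L^2(\RR^6)\to H^{-N}(\RR^6)$ has norm $O(|a|^N)$, and
multiplication by $\chi_\rho v^\lambda$ has norm $O(\rho^{|\lambda|})$ on
$H^{-N}$. Thus
\begin{equation}\label{err2}
\|\one_{|\xi|\le R^2,\,|\eta|\le R}\,\widehat{\chi_\rho Zu}\|_{L^2}
=O(\rho^CR^{2N}|a|^N)=O(\rho^CR^{-6N}).
\end{equation}

\subsection{Damping in the space variable}

The region $|\xi|\ge R^2$, $|\eta|\le R$ remains. Here we use a multiplier
which is monotone along the transport flow, a standard device in kinetic
hypoellipticity, cf. \cite{MX}. Let
\[
\cK=\chi_\rho\,q(D_x,D_v)\,\chi_\rho,\qquad
q(\xi,\eta)=\frac{\Lambda R}{|\xi|}\arctan\Big(\frac{\xi\cdot\eta}{R|\xi|}\Big)\one_{|\xi|\ge R^2}.
\]
Then $|q|\le2\Lambda/R$ and
$\xi\cdot\nabla_\eta q\ge\frac\Lambda2\one_{|\xi|\ge R^2,\,|\eta|\le R}$.
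For fixed $\xi$, the operator $\cK$ has norm $O(\rho^3\Lambda/R)$ on $L^2_v$,
$V_0$ and $V_1$, hence on $V$. This tends to $0$ with $a$. Since $\tr$
commutes with $\chi_\rho$ and becomes $\p_t-\xi\cdot\nabla_\eta$ in Fourier
variables, the regularization used for \eqref{id} gives
\[
\frac d{dt}(\cK Zu,Zu)+c\Lambda\|\one_{|\xi|\ge R^2,\,|\eta|\le R}\,\widehat{\chi_\rho Zu}\|^2_{L^2}
\le2\big|\big((\tr)Zu,\cK Zu\big)\big| .
\]
By \eqref{Eu}, the right side is at most $o(1)(\|u\|_Y+\cR)\|u\|_Y$. Put
\[
\cF=E(u)+\sum c_Z(\cK Zu,Zu),
\]
so that $\cF\sim\|u\|_X^2$ for small $a$. Combining the last inequality with
\eqref{Eu} and \eqref{highv}--\eqref{err2}, and recalling that
$|a|^N=R^{-8N}$, we obtain
\begin{equation}\label{damp}
\frac d{dt}\cF+c\Lambda\cF+c\|u\|_Y^2\le
C_N\big((1+\|g\|_Y^2)\cF+\|S_2\|^2_{Y_-}+|a|^N\big).
\end{equation}

\subsection{Higher order regularity}

By the induction hypothesis, $\cF(t_{N-1})=O(|a|^{N-1})$. Gronwall's lemma
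gives
\[
\cF(t)=O\big(e^{-c\Lambda(t-t_{N-1})}|a|^{N-1}+|a|^N\big).
\]
Since $t_N-t_{N-1}\ge C_1N^{p-1}/\kappa'$, we can choose $C_1$, independently
of $N$, so that $c\Lambda(t_N-t_{N-1})\ge8\log R$. Then $\cF=O(|a|^N)$ on
$[t_N,T]$. Integrating \eqref{damp} over this interval completes the proof of
Theorem \ref{gain}.

For fixed $t$, the map $(y,w)\mapsto(y+tw,w)$ is an isomorphism. By
Plancherel's formula and averaging over $|a|\le1/L$, estimate \eqref{HN}
implies $\|\one_{|D_{x,v}|\ge L}\tilde g(t)\|_{L^2}=O(L^{-N/2})$ as
$L\to\infty$, uniformly on $[t_N,T]$. So $\tilde g$ and $f-\mu$ belong to
$L^\infty([t_N,T];H^s)$ for $s<N/2$. We always have $s_*\ge0$. If
$0<\kappa<\infty$, the choice $\kappa'=\kappa/2$ now gives the lower bound in
Theorem \ref{theo2}.

If $\kappa=\infty$, then $\kappa'$ is arbitrary, so
$\tilde g\in L^\infty_{loc}(]0,\infty[;H^s)$ for all $s$. By interpolation
with the Gaussian decay, the same holds with $H^s_\ell$ for all $s,\ell$. By
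\eqref{leib} and \eqref{up1}, the right side of \eqref{tilde} lies in the
same class, and hence so does $\p_t\tilde g$. Differentiating \eqref{tilde}
repeatedly in $t$ gives $\tilde g\in C^\infty(]0,\infty[\times\RR^6)$. This
is Theorem \ref{theo1}(i).

\section{Global existence}\label{s7}

Put $g^\flat=\one_{|D_x|\le1}\pP g$, and define the dissipation rate
\[
\cD(g)=\|g-g^\flat\|_Y^2+\|\nabla_xg^\flat\|^2_{L^2}.
\]

\begin{theo}\label{global}
If $\pP S=0$, the solution $u$ of \eqref{LE} satisfies
\[
\sup_{t\ge0}\|u\|_X^2+\int_0^\infty\cD(u)\,dt\lesssim\|u_0\|_X^2+\int_0^\infty\|S\|^2_{Y_-}dt .
\]
\end{theo}

\subsection{Macroscopic energy estimate}

We use a compensating function, following Kawashima \cite{kawa}; see also
\cite{guo-whole}. Fix $\xi\ne0$ and let $a=v\cdot\xi/|\xi|$. Let $\pP_0$ be
the projection onto $\sqrt\mu$, and set
\[
J=(\iI-\pP)a\pP+\delta\,a\pP_0,\qquad
I(\phi)=\mathrm{Re}\big\{(a\phi,J\phi)-(\phi,Ja\phi)\big\}.
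\]
For $\delta=0$ and $\phi\in\cN$, we have $I(\phi)=\|(\iI-\pP)a\phi\|^2$,
which vanishes only on multiples of $\sqrt\mu$. The coefficient of $\delta$
equals $1$ at $\phi=\sqrt\mu$. Hence $I$ is positive definite on $\cN$ for a
small $\delta>0$, uniformly in $\xi$ by rotation. As $J$ has finite rank and
a kernel in the Schwartz class, for all $\phi\in V$,
\[
I(\phi)\ge c\|\pP\phi\|^2_{L^2}-C\tn{(\iI-\pP)\phi}^2 .
\]
Let $\hat u$ be the Fourier transform in $x$. Since $J(\hat S-\cL\hat u)=0$,
\[
\frac d{dt}\mathrm{Im}(\hat u,J\hat u)=-|\xi|I(\hat u)+\mathrm{Im}(\hat S-\cL\hat u,J\hat u).
\]
Multiply this by $\delta'|\xi|\la\xi\ra^{-2}$, with $\delta'$ small, and add
the energy identity. Proposition \ref{coer} and $\pP S=0$ give
\[
\frac d{dt}\Big\{\|\hat u\|^2_{L^2_v}+\frac{\delta'|\xi|}{\la\xi\ra^2}\mathrm{Im}(\hat u,J\hat u)\Big\}
+c\tn{(\iI-\pP)\hat u}^2+\frac{c|\xi|^2}{\la\xi\ra^2}\|\pP\hat u\|^2_{L^2_v}
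\lesssim\|\hat S\|_{V'}^2 .
\]
Integration against $\la\xi\ra^{2k}d\xi\,dt$ yields
\begin{equation}\label{macro}
\sup_t\|u\|^2_{H^k_xL^2_v}+\int_0^\infty\big(\|u-u^\flat\|^2_{H^k_xV}
+\|\nabla_xu^\flat\|^2_{L^2}\big)dt\lesssim\|u_0\|_X^2+\int_0^\infty\|S\|^2_{Y_-}dt .
\end{equation}

\subsection{Microscopic energy estimate}

We have
\[
(\tr+\cL)(u-u^\flat)=S+\one_{|D_x|\le1}\pP(v\cdot\nabla_xu)-v\cdot\nabla_xu^\flat .
\]
The $Y_-$ norms of the last two terms, as well as
$\|W^{-2}(u-u^\flat)\|_{H^k_xL^2_v}$, are
$\lesssim\|u-u^\flat\|_{H^k_xV}+\|\nabla_xu^\flat\|_{L^2}$. Moreover
$\|u^\flat\|_X\lesssim\|u\|_{L^2}$. We apply \eqref{energy} to $u-u^\flat$,
integrate in time and use \eqref{macro}. This proves Theorem \ref{global}.

\subsection{Construction of the solution}\label{fixed}

The function $g^\flat$ is a finite sum of products $c(x)\phi(v)$ with
$\phi\in\cN$ and $\hat c$ supported in the unit ball. In three dimensions,
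$\|\hat c\|_{L^1}\lesssim\|\nabla c\|_{L^2}$. Applying \eqref{lin} to these
products and \eqref{bil} to $g-g^\flat$, we get
\[
\|\Gamma(f,g)\|_{Y_-}\lesssim\|f\|_X\cD(g)^{1/2}.
\]
Consider the Banach space of $g\in C([0,\infty[;X)$ with finite norm
$(\sup_t\|g\|_X^2+\int_0^\infty\cD(g)dt)^{1/2}$. Map $g$ to the solution of
\eqref{LE} with data $g_0$ and source $\Gamma(g,g)$. Since
$\pP\Gamma(g,g)=0$, Theorem \ref{global} shows that this is a contraction of
the ball of radius $C\|g_0\|_X$ when $\|g_0\|_X\le\varepsilon_0$. For small
$\varepsilon_0$, the fixed point satisfies \eqref{small}. Together with
Sections \ref{s5} and \ref{s6}, this proves all of Theorem \ref{theo1} except
(ii).

The construction also applies to complex data. For $h\in X$, let $u_h$ be the
solution of \eqref{LE} with $S=0$ and $u_0=h$. If
$\|h\|_X\le\varepsilon_0/2$ and $|z|<2$, let $g^z$ be the fixed point for the
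data $zh$. The iterates starting from $0$ are polynomials in $z$ and converge
uniformly. Hence $z\mapsto g^z$ is bounded and holomorphic with values in
$L^\infty([0,\infty[;X)$, and
\begin{equation}\label{deriv}
g^z=zu_h+O(z^2).
\end{equation}

\section{Persistence of singularities}\label{s8}

From now on $\kappa<\infty$. We use the two-constants theorem
\cite[Section 4.3]{ransford} in the following form. Let $U$ be subharmonic
and $U\le0$ in a domain with non-polar boundary. If $\limsup U\le-A\le0$ at
each point of a closed boundary set $E$, then $U(z)\le-A\,\omega_E(z)$, where
$\omega_E$ is the harmonic measure of $E$.

\subsection{Reduction to the linearized equation}

\begin{lemm}\label{amp}
Let $h$ and $g^z$ be as in Section \ref{fixed}. Let $\Pi_R$, $R\ge1$, be
uniformly bounded linear maps from $L^\infty([0,\infty[;X)$ to a Hilbert
space. Let $E\subset\,]0,1]$ be compact and $s>0$. If
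$\sup_{z\in E}\|\Pi_Rg^z\|=O(R^{-s})$, then $\|\Pi_Ru_h\|=O(R^{-c|E|s})$,
where $c>0$ is an absolute constant.
\end{lemm}

\begin{proof}
The function $U(z)=\log\|\Pi_Rg^z/z\|$ is subharmonic, and is bounded above
on $|z|\le3/2$ uniformly in $R$. By \eqref{deriv}, $U(0)=\log\|\Pi_Ru_h\|$.
In each half-disc $\{|z|<3/2,\ \pm\mathrm{Im}\,z>0\}$, the harmonic measure
of $E$ is $\gtrsim|E|$ at the points with $|z|=1$ and
$|\mathrm{Im}\,z|\ge1/2$. At these points, $U\le O(1)-c|E|s\log R$. The
sub-mean inequality on the unit circle concludes the proof.
\end{proof}

Fix an integer $j\ge4$ such that $H^j_j(\RR^6)\subset X$, and let $\HH$ be
the real Hilbert space $H^j(\RR^3_x;H^j_j(\RR^3_v))\subset H^j_j(\RR^6)$. By
Sobolev's inequality, every $h\in\HH$ has the majorant
\begin{equation}\label{major}
h^\dagger=\sum_{n\in\mathbb Z^6}\|h\|_{L^\infty(n+[0,1]^6)}\,\chi(|\cdot-n|/3)\ge|h|,
\qquad h^\dagger\in H^j_j(\RR^6).
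\end{equation}
So $h$ is the difference of the non-negative elements $h^\dagger+h$ and
$h^\dagger$ of $X$.

\subsection{Complex collision frequency}

For $\zeta\in\RR^3$ and $\mathrm{Re}\,z>0$, let $E_z(\tau)$ be the solution
operator of
\[
\p_\tau w+iv\cdot\zeta\,w+z\cL w=0
\]
in $L^2_v$. It is constructed as in Theorem \ref{linear}, and
\begin{equation}\label{Ez}
\frac d{d\tau}\|w\|^2_{L^2}+2(\mathrm{Re}\,z)(\cL w,w)=0 .
\end{equation}
Thus $E_z(\tau)$ is a contraction semigroup. The energy estimate for
difference quotients shows that it is holomorphic in $z$. Write $U_\xi(t)$
for $E_1(t)$ with $\zeta=\xi$, so that $\hat u_h(t,\xi)=U_\xi(t)\hat h(\xi)$.
The point is that a real parameter $z=t$ is the physical time:
\begin{equation}\label{scale}
E_t(\tau)=U_{\zeta/t}(t\tau).
\end{equation}

\begin{lemm}\label{cont}
Let $0<T<T'$ and $0\le\tau_0<1$. Let $\phi_0\in\cS$ with
$\|\phi_0\|_{L^2}=1$, put $\phi_\tau=e^{-i\tau v\cdot\zeta}\phi_0$, and
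suppose that $\tn{\phi_\tau}^2\le\Lambda$ for $0\le\tau\le1$. Let
$w_z\in L^2_v$ be holomorphic for $\mathrm{Re}\,z>0$, with
\[
\|w_z-\phi_{\tau_0}\|_{L^2}\le\tfrac18(1+|z|/T).
\]
Then $F(z)=(E_z(1-\tau_0)w_z,\phi_1)$ satisfies
\[
\int_T^{T'}|F(t)|^2dt\ge T\,e^{-C(1+T\Lambda)},
\]
where $C$ depends only on $\gamma$, $M_b$ and $T'/T$.
\end{lemm}

\begin{proof}
Let $w(\tau)=E_z(\tau-\tau_0)w_z$. Then
$\frac d{d\tau}(w,\phi_\tau)=-z(\cL w,\phi_\tau)$. For real $z\in\,]0,T]$,
the Cauchy--Schwarz inequality for $\cL$ and \eqref{Ez} give
\[
|F(z)-1|\le\frac14+\Big(z\int_{\tau_0}^1(\cL w,w)d\tau\Big)^{1/2}
\Big(z\int_{\tau_0}^1(\cL\phi_\tau,\phi_\tau)d\tau\Big)^{1/2}
\le\frac14+C(z\Lambda)^{1/2}.
\]
The function $G(z)=F(Tz)/(2+2z)$ is holomorphic with $|G|\le1$ in the right
half-plane. By the last estimate, $|G(z_0)|\ge1/6$ at
$z_0=c/(1+T\Lambda)\le1/2$.

Let $I=[1,T'/T]$. The harmonic measure $\omega_I$ in
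$\{\mathrm{Re}\,z>0\}\setminus I$ is positive and vanishes on the imaginary
axis. By Hopf's lemma, $\omega_I(z_0)\ge cz_0$. The two-constants theorem,
applied to $\log|G|$, gives
\[
\max_I|G|\ge6^{-1/\omega_I(z_0)}\ge e^{-C(1+T\Lambda)}.
\]
By Cauchy's estimate, $|G'|\le1$ on $I$. Hence
$\int_I|G|^2\ge c\max_I|G|^3$, and the lemma follows.
\end{proof}

\subsection{The upper bound for the Sobolev index}

We can now finish the proof of Theorem \ref{theo2}. Let $T>0$,
$I=[T,2T]$ and $0<s<s_*(T)$. Take $h\ge0$ with $\|h\|_X\le\varepsilon_0/2$.
The norm of $\sqrt\mu g^z$ in $L^2(I;H^s)$ is finite and lower semicontinuous
for $z\in[1/2,1]$. It is therefore bounded on a compact set of measure at
least $1/4$. Lemma \ref{amp}, with
$\Pi_Rg=\one_{|D_{x,v}|\ge R}(\sqrt\mu g)|_I$, gives
\[
\sqrt\mu\,u_h\in L^2(I;H^{c_0s}(\RR^6)),
\]
where $c_0>0$ is absolute. By \eqref{major} and linearity, this holds for all
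$h\in\HH$. By the closed graph theorem,
\begin{equation}\label{graph}
\|\sqrt\mu\,u_h\|_{L^2(I;H^{c_0s})}\le C_{s,T}\|h\|_{\HH}.
\end{equation}

Put $A=(1+\kappa T)^{1/p}$. There are arbitrarily large $R$ with
\[
T\psi(R^2)\le A^p(2\log R)^p .
\]
Fix a unit vector $\mathbf n$, and let $\phi_0$ be a fixed real function in
$C_0^\infty(\{|v|<1\})$, of $L^2$ norm one, translated by $\rho\mathbf n$.
Here $\rho=0$ if $\gamma\ge0$, and $\rho^2=A\log R$ if $\gamma<0$. For
$|\zeta-R\mathbf n|\le1$ and large $R$, Lemma \ref{norm}(a) gives
\[
T\tn{\phi_\tau}^2\lesssim(A\log R)^{1-p}\,T\psi(R^2)\lesssim A\log R .
\]
Apply Lemma \ref{cont} with $\tau_0=0$ and $w_z=\phi_0$. By \eqref{scale},
$|F(t)|\lesssim e^{\rho^2}\|\sqrt\mu\,U_{\zeta/t}(t)\phi_0\|_{L^2}$. We
integrate in $\zeta$ and substitute $\xi=\zeta/t$. For large $R$, this gives
\[
\int_I\int_{\Omega_R}\|\sqrt\mu\,U_\xi(t)\phi_0\|^2_{L^2}\,d\xi\,dt\ge R^{-CA},
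\qquad\Omega_R=\Big\{\frac R{4T}\le|\xi|\le\frac{2R}T\Big\}.
\]
Take $\hat h=\one_{\Omega_R}(\xi)\phi_0(v)$ in \eqref{graph}. Since
$\|h\|_\HH=O(R^{j+2})$, letting $R\to\infty$ yields $c_0s\le CA+j+2$. Theorem
\ref{theo2} is proved.

\subsection{Singularities in every open set}

For $\gamma<0$, the oscillations just used move to infinite velocity as
$R\to\infty$. To detect them in a bounded set of velocities, we use the tail
of $\cL\phi$ for compactly supported $\phi$. In this subsection, constants
may also depend on $\nu$, $\phi$ and the time interval.

\begin{lemm}\label{tail}
Let $\Omega\subset\RR^3$ be open and non-empty. There are a real
$\phi\in C_0^\infty(\Omega)$, a unit vector $\mathbf n$ and $\rho_0>0$ such
that
\[
\cL\phi(v)\ge e^{-\rho^2}\qquad\text{if }\rho\ge\rho_0\text{ and }|v-\rho\mathbf n|\le1 .
\]
\end{lemm}

\begin{proof}
Choose $w_0\in\Omega$, and $\mathbf n$ with $w_0\in\RR\mathbf n$. Let
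$\phi=\sqrt\mu\,q$, where $q\in C_0^\infty(\Omega)$ is non-negative, non-zero
and supported in $|w-w_0|\le1/2$. For large $\rho$ and
$|v-\rho\mathbf n|\le1$, we have $q(v)=0$ and
\[
\cL\phi(v)=\sqrt\mu\int(I_1-I_2)\,d\nu(\theta),\quad
I_1=\iint r^\gamma\mu_*(q_*-q'_*)\,dv_*de,\quad
I_2=\iint r^\gamma\mu_*q'\,dv_*de .
\]
Use \eqref{regular} with the roles of $v$ and $v_*$ exchanged. With
$d=|w-v|\tan(\theta/2)$ and $e\perp w-v$, it gives
\[
I_1=\int|w-v|^\gamma q(w)\Big\{\mu(w)-c_\theta^{-3-\gamma}\int\mu(w+d\,e)\,de\Big\}dw .
\]
The component of $w$ orthogonal to $w-v$ has length
$|w\wedge v|/|w-v|\le1$ for large $\rho$. Hence
$\int\exp(-d\,w\cdot e)\,de\le\exp(d^2/4)$, and the inner integral above is
at most $\mu(w)\exp(-d^2/4)$. Also
$c_\theta^{-3-\gamma}\le\exp(2\tan^2(\theta/2))$. Once $|w-v|\ge4$, the
braces are $\gtrsim\theta^2\mu(w)$. Thus $I_1\gtrsim\theta^2\rho^\gamma$.

In $I_2$, the velocity $v'$ is bounded and
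$|v'-v_*|=|v-v'|\cot(\theta/2)$. Since $\cot(\theta/2)\ge\pi/(2\theta)$, we
have $|v_*|\ge\rho/\theta$ and $1\le r\lesssim|v_*|$ for large $\rho$. So
\[
I_2\lesssim\int_{|v_*|\ge\rho/\theta}|v_*|\mu_*\,dv_*\lesssim(\theta/\rho)^4 .
\]
Therefore $\cL\phi(v)\gtrsim\rho^\gamma\sqrt{\mu(v)}$ for large $\rho$, which
implies the claim.
\end{proof}

Let $\|\cdot\|_-$ be the norm of the dual of $H^j_j(\RR^3_v)$.

\begin{prop}\label{diverge}
Let $\Phi=\cL\phi\in\cS$, with $\phi$ as in Lemma \ref{tail}. For every
compact interval $I\subset\,]0,\infty[$ of positive length, there is
$N\in\NN$ such that
\[
\int_I\int_{\RR^3}|\xi|^{4N}\la\xi\ra^{-2j}\|U_\xi(t)\Phi\|_-^2\,d\xi\,dt=\infty .
\]
\end{prop}

\begin{proof}
Let $R\to\infty$ along a sequence with $\psi(R^2)\le C(\log R)^p$, and let
$|\zeta-R\mathbf n|\le1$. Take $\rho=\rho_0$ if $\gamma\ge0$, and
$\rho^2=\frac14\log R$ if $\gamma<0$. Write
$\chi(|y|/2)=\int k(s)e^{-isy}ds$ with $k\in\cS(\RR)$, and set
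\[
\phi_0=\sigma_R^{-1}\chi\Big(\frac12\Big|\frac{v\cdot\zeta}{|\zeta|}-\rho\Big|\Big)\Phi,
\]
where $\sigma_R>0$ is chosen so that $\|\phi_0\|_{L^2}=1$. By Lemma
\ref{tail}, $\sigma_R\ge e^{-\rho^2}\ge R^{-1/4}$. The function $\phi_0$ is
supported in $|v|\ge\rho-4$. For either sign of $\gamma$, we get
\[
|\phi_\tau|_0^2\lesssim(\log R)^{1-p},\qquad|\phi_\tau|_1\lesssim R^{5/4},\qquad
\|\phi_1\|_{H^j_j}\lesssim R^{j+1}.
\]
By Lemma \ref{norm}(a), $\tn{\phi_\tau}^2\lesssim\log R$.

We now extract this wave packet from $\Phi$ by averaging over short times.
Let $S=R^\delta$ with $\delta>0$ small, let $\tau_0=S/|\zeta|$, and put
\[
w_z=\sigma_R^{-1}\int_{|s|\le S}k(s)e^{is\rho}E_z(\tau_0+s/|\zeta|)\Phi\,ds .
\]
If $E_z(\tau)$ is replaced by $e^{-i\tau v\cdot\zeta}$ and the integral is
extended to $\RR$, the result is exactly $\phi_{\tau_0}$. By Duhamel's
formula and the continuity of $\cL$ on $\cS$, for $0\le\tau\le2\tau_0$,
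\[
\|E_z(\tau)\Phi-e^{-i\tau v\cdot\zeta}\Phi\|_{L^2}
\le|z|\int_0^\tau\|\cL(e^{-i\tau'v\cdot\zeta}\Phi)\|_{L^2}\,d\tau'
\lesssim|z|S^C/R .
\]
Fix $\delta$ so that $S^C\le R^{1/2}$, where we may assume $C\ge1$. As
$\int_{|s|>S}|k|=O(R^{-1})$, we obtain
\[
\|w_z-\phi_{\tau_0}\|_{L^2}\lesssim(1+|z|)R^{-1/4}.
\]
Lemma \ref{cont} therefore applies on an interval $[T,T']$ interior to $I$,
and gives $\int_T^{T'}|F|^2dt\ge R^{-C}$ for large $R$. By the semigroup
property and \eqref{scale}, with $\xi=\zeta/t$,
\[
|F(t)|^2\lesssim R^{2j+3}\int_{|s|\le S}|k(s)|\,
\big\|U_\xi(t+s/|\xi|)\Phi\big\|_-^2\,ds .
\]
Integrate in $\zeta$ and $t$. Change variables first from $\zeta$ to $\xi$,
and then from $t$ to $t+s/|\xi|$, which lies in $I$ for large $R$. We find
\[
\int_I\int_{|\xi|\ge R/(2T')}\|U_\xi(t)\Phi\|_-^2\,d\xi\,dt\ge R^{-C'}
\]
for arbitrarily large $R$, with $C'$ fixed. Any $N$ with $4N-2j>C'$ will do.
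\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}(ii)]
Call a box a set $O=I\times\Omega_x\times\Omega_v$, where
$I\subset\,]0,\infty[$ is a compact interval of positive length and
$\Omega_x,\Omega_v$ are closed balls of positive radius, all with rational
parameters. There are countably many boxes.

\smallskip\noindent{\bf Step 1. The linearized equation.}
Fix a box $O$. Let $x_0$ be the centre of $\Omega_x$, and take $\phi$ and
$\Phi$ as above for the interior of $\Omega_v$. If $u_h$ is smooth near $O$,
then
\[
\bar u_h(t,x):=\int u_h\Phi\,dv=-\int\phi\,(\tr)u_h\,dv
\]
is smooth near $I\times\Omega_x$. Let
$\vartheta_\eta=\eta^{-3}\vartheta(\cdot/\eta)$ be a mollifier with compact
support. The numbers
\[
L_{t,\eta}(h)=(\vartheta_\eta*\Delta_x^N\bar u_h)(t,x_0)
\]
are then bounded for $t\in I$ and $0<\eta\le\eta_0$, where $\eta_0$ depends
only on $O$. Each $L_{t,\eta}$ is a bounded functional on $\HH$. The operator
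$iv\cdot\xi+\cL$ is symmetric for the bilinear pairing, so
$\int(U_\xi(t)\hat h)\Phi\,dv=\int\hat h\,U_\xi(t)\Phi\,dv$. Hence
\[
\|L_{t,\eta}\|^2=c\int|\hat\vartheta(\eta\xi)|^2|\xi|^{4N}\la\xi\ra^{-2j}
\|U_\xi(t)\Phi\|_-^2\,d\xi .
\]
By Proposition \ref{diverge} and Fatou's lemma, these norms are unbounded for
a suitable $N$. By the Banach--Steinhaus theorem, the set of $h\in\HH$ for
which $u_h$ is smooth near $O$ is meagre. So there is $h_0\in\HH$ such that
$u_{h_0}$ is smooth near no box.

For $\alpha\in[0,1]$, the function $h=h_0^\dagger+\alpha h_0$ is
non-negative. For each box, at most one $\alpha$ makes $u_h$ smooth near it.
We choose $\alpha$ outside this countable set and normalize $h$ so that
$\|h\|_X=\varepsilon_0/2$. Then $h\ge0$, and $u_h$ is smooth on no open set.

\smallskip\noindent{\bf Step 2. The nonlinear equation.}
Fix a box and a non-zero $\varphi\in C_0^\infty$ supported in its interior.
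Suppose that the set of $z\in\,]0,1[$ with
$\varphi g^z\in H^\infty(\RR^7)$ has positive measure. For each $s\in\NN$,
the function $z\mapsto\|\varphi g^z\|_{H^s}$ is lower semicontinuous, and is
finite on this set. Removing a sufficiently small subset for each $s$, we
find a compact set $E$ of positive measure on which each of these norms is
bounded. Lemma \ref{amp}, with $\Pi_Rg=\one_{|D_{t,x,v}|\ge R}(\varphi g)$,
now applies for every $s$ with the same $E$. It gives
$\varphi u_h\in H^\infty(\RR^7)$, which contradicts Step 1.

Taking the union of these null sets over all boxes, we conclude that for
almost every $z\in\,]0,1[$ the solution $g^z$ is smooth on no open set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg,
Entropy dissipation and long-range interactions, {\it Arch. Ration. Mech.
Anal.} {\bf 152} (2000), 327--355.

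\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang,
Global existence and full regularity of the Boltzmann equation without
angular cutoff, {\it Comm. Math. Phys.} {\bf 304} (2011), 513--581;
arXiv:0912.1426.

\bibitem{AMUXY1} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang,
The Boltzmann equation without angular cutoff in the whole space: I, Global
existence for soft potential, {\it J. Funct. Anal.} {\bf 262} (2012),
915--1010.

\bibitem{AMUXY2} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang,
The Boltzmann equation without angular cutoff in the whole space: II, Global
existence for hard potential, {\it Anal. Appl.} {\bf 9} (2011), 113--134.

\bibitem{AMUXY3} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang,
The Boltzmann equation without angular cutoff in the whole space: III,
Qualitative properties of solutions, arXiv:1008.3442.

\bibitem{BHRV} J.-M. Barbaroux, D. Hundertmark, T. Ried and S. Vugalter,
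Strong smoothing for the non-cutoff homogeneous Boltzmann equation for
Maxwellian molecules with Debye--Yukawa type interaction, arXiv:1512.05134.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, {\it Interpolation Spaces},
Springer, 1976.

\bibitem{bobylev} A. V. Bobylev, The theory of the nonlinear spatially
uniform Boltzmann equation for Maxwell molecules, {\it Sov. Sci. Rev. C Math.
Phys.} {\bf 7} (1988), 111--233.

\bibitem{BD} L. Boudin and L. Desvillettes, On the singularities of the
global small solutions of the full Boltzmann equation, {\it Monatsh. Math.}
{\bf 131} (2000), 91--108.

\bibitem{CLX} J.-L. Chen, W.-X. Li and C.-J. Xu, Sharp regularization effect
for the non-cutoff Boltzmann equation with hard potentials, arXiv:2305.02861.

\bibitem{CNY} K. Chen, Q.-H. Nguyen and T. Yang, Scaling-critical theory for
the Boltzmann and Landau equations, arXiv:2509.14845.

\bibitem{DS} D. Deng and S. Sakamoto, Uniqueness and zeroth-order analysis of
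weak solutions to the non-cutoff Boltzmann equation, arXiv:2602.15601.

\bibitem{DLY} R. Duan, M.-R. Li and T. Yang, Propagation of singularities in
the solutions to the Boltzmann equation near equilibrium, {\it Math. Models
Methods Appl. Sci.} {\bf 18} (2008), 1093--1114.

\bibitem{DLL} R. Duan, W.-X. Li and L. Liu, Gevrey regularity of mild
solutions to the non-cutoff Boltzmann equation, arXiv:2105.00474.

\bibitem{DLSS} R. Duan, S. Liu, S. Sakamoto and R. M. Strain, Global mild
solutions of the Landau and non-cutoff Boltzmann equations, {\it Comm. Pure
Appl. Math.} {\bf 74} (2021), 932--1020.

\bibitem{GL} L. Glangetas and H.-G. Li, Sharp regularity and Cauchy problem
of the spatially homogeneous Boltzmann equation with Debye--Yukawa potential,
arXiv:1512.06665.

\bibitem{GS} P. T. Gressman and R. M. Strain, Global classical solutions of
the Boltzmann equation without angular cut-off, {\it J. Amer. Math. Soc.}
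{\bf 24} (2011), 771--847.

\bibitem{guo-landau} Y. Guo, The Landau equation in a periodic box, {\it
Comm. Math. Phys.} {\bf 231} (2002), 391--434.

\bibitem{guo-soft} Y. Guo, Classical solutions to the Boltzmann equation for
molecules with an angular cutoff, {\it Arch. Ration. Mech. Anal.} {\bf 169}
(2003), 305--353.

\bibitem{guo-whole} Y. Guo, The Boltzmann equation in the whole space, {\it
Indiana Univ. Math. J.} {\bf 53} (2004), 1081--1094.

\bibitem{HW} P. Hartman and A. Wintner, On the infinitesimal generators of
integral convolutions, {\it Amer. J. Math.} {\bf 64} (1942), 273--298.

\bibitem{HZ1} L.-B. He and Y.-L. Zhou, Asymptotic analysis of the linearized
Boltzmann collision operator from angular cutoff to non-cutoff,
arXiv:1805.02151.

\bibitem{HZ2} L.-B. He and Y.-L. Zhou, Boltzmann equation with cutoff
Rutherford scattering cross section near Maxwellian, arXiv:2009.07598.

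\bibitem{IS} C. Imbert and L. Silvestre, Global regularity estimates for the
Boltzmann equation without cut-off, {\it J. Amer. Math. Soc.} {\bf 35}
(2022), 625--703.

\bibitem{kawa} S. Kawashima, The Boltzmann equation and thirteen moments,
{\it Japan J. Appl. Math.} {\bf 7} (1990), 301--320.

\bibitem{KS} V. Knopova and R. L. Schilling, A note on the existence of
transition probability densities of L\'evy processes, {\it Forum Math.} {\bf
25} (2013), 125--149.

\bibitem{LMPX} N. Lerner, Y. Morimoto, K. Pravda-Starov and C.-J. Xu, Phase
space analysis and functional calculus for the linearized Landau and
Boltzmann operators, {\it Kinet. Relat. Models} {\bf 6} (2013), 625--648.

\bibitem{LM} J.-L. Lions and E. Magenes, {\it Non-Homogeneous Boundary Value
Problems and Applications}, Vol. I, Springer, 1972.

\bibitem{MS} Y. Morimoto and S. Sakamoto, Global solutions in the critical
Besov space for the non-cutoff Boltzmann equation, {\it J. Differential
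Equations} {\bf 261} (2016), 4073--4134.

\bibitem{MUXY} Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang, Regularity of
solutions to the spatially homogeneous Boltzmann equation without angular
cutoff, {\it Discrete Contin. Dyn. Syst.} {\bf 24} (2009), 187--212.

\bibitem{MX} Y. Morimoto and C.-J. Xu, Hypoellipticity for a class of kinetic
equations, {\it J. Math. Kyoto Univ.} {\bf 47} (2007), 129--152.

\bibitem{mouhot} C. Mouhot, Explicit coercivity estimates for the linearized
Boltzmann and Landau operators, {\it Comm. Partial Differential Equations}
{\bf 31} (2006), 1321--1348.

\bibitem{ransford} T. Ransford, {\it Potential Theory in the Complex Plane},
Cambridge University Press, 1995.

\bibitem{SS} L. Silvestre and S. Snelson, Solutions to the non-cutoff
Boltzmann equation uniformly near a Maxwellian, arXiv:2106.03909.

\bibitem{TW} Y. Tu and S. Wang, On the Villani conjecture for measure-valued
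solutions to the homogeneous Boltzmann equation with Debye--Yukawa potential,
arXiv:2611.39104.

\bibitem{ukai} S. Ukai, On the existence of global solutions of mixed problem
for non-linear Boltzmann equation, {\it Proc. Japan Acad.} {\bf 50} (1974),
179--184.

\end{thebibliography}
\end{document}
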